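# The spectrum of traffic independent random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Male proved that independent permutation invariant families of random matrices are asymptotically traffic independent. This determines limiting spectral distributions but does not locate individual eigenvalues. For matrices bounded in operator norm, we prove that with high probability every eigenvalue of a self-adjoint polynomial in such families is close to the spectrum of one of two explicit operators. These operators are attached to the trace and to the anti-trace of the traffic product. The matrices may be dense, and the convergence and factorization hypotheses are replaced by tightness. Smooth linear statistics are approximated at the optimal rate $1/N$. We deduce a strong asymptotic freeness theorem for matrices conjugated by uniform permutations, and a Friedman bound for the configuration model with arbitrary degrees.

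## Introduction

### Presentation of the article

For unitarily invariant matrices, asymptotic freeness holds in a strong form, in which polynomials have no outlying eigenvalues [HT, CM]. For permutation invariant matrices, Male [M] showed that freeness must be replaced by traffic independence. Au, Cébron, Dahlqvist, Gabriel and Male [ACDGM] then obtained asymptotic freeness over the diagonal. Imbert [I] quantified this for the diagonal of the resolvent of a sum, away from the spectrum. None of these results detects a bounded number of eigenvalues.

Outliers have been controlled in particular models. Bordenave and Collins [BC] proved strong convergence for uniform permutations and matchings, extending Friedman's theorem [F]. Chen, Garza-Vargas, Tropp and van Handel [CGTV] gave a new proof, which Barbieri and Jezernik [BJ] extended to free products of finite groups. With a sparse bistochastic matrix, spectral gap bounds are known for its product [BQZ] and its convex combination [T] with a uniform permutation. To our knowledge, no such result was available for general polynomials in general permutation invariant matrices.

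Theorem 1.2 below provides one. It is stated in terms of a deterministic equivalent, and Example 5.2 shows that limiting data cannot suffice. The bound is attained in the sense of Theorem 1.3.

The proof has two parts. We first bound the $1/N$ correction to the mean spectral measure as a Schwartz distribution. We then locate its support from its moments. This scheme comes from [HT, S, CGTV]. For general deterministic matrices the dimension is no longer a free parameter, so we obtain the first bound by interpolating between two copies of the model and a model of twice the size, in the spirit of [GT, BGT]. The second part decomposes a walk at the first time it closes a cycle, and this is where the anti-trace appears.

Section 1 states the results. Sections 2 and 3 contain the two estimates, and Section 4 combines them. Section 5 treats applications and counterexamples.

### Notations and preliminaries

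Families of matrices are finite and are written in bold. We denote by $\mathbf U=(U_1,\dots,U_d)$ independent uniform permutation matrices, by $\mathbb 1$ the constant vector, and by $\mathbb J$ the orthogonal projection on it. A *polynomial* is a ${}^*$-polynomial with coefficients in $\mathrm M_r(\mathbb C)$, for an arbitrary $r$. Entries of operators on $\mathbb C^r\otimes\ell^2$ are $r\times r$ blocks. All traces $\mathrm{Tr}$ and $\mathrm{tr}$ are unnormalized.

A *test graph* $T=(V,E)$ is a finite connected directed graph whose edges $e$ are labelled by matrices $A_e$ of a family $\mathbf A$ or by their adjoints. For matrices of size $N$, set
$$\tau_{\mathbf A}[T]=\frac1N\sum_{\phi:V\to[N]}\ \prod_{e=(v,w)\in E}A_e(\phi(w),\phi(v)).$$
This *traffic distribution* is unchanged if $\mathbf A$ is conjugated by a permutation or replaced by $\mathbf A\otimes I_n$.

A sequence of deterministic families is *traffic bounded* if the operator norms are bounded and $\tau[T]$ is bounded for each $T$. One may adjoin polynomials in the matrices without losing this property. One may also adjoin $\mathbb J$, since deleting $c$ edges from $T$ leaves at most $c+1$ components.

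**Theorem A** ([M, Theorem 1.8]). *Consider independent families, all but possibly one permutation invariant. Suppose that for each family $\mathbb E\,\tau[T]$ converges and $\mathbb E\prod_i\tau[T_i]-\prod_i\mathbb E\,\tau[T_i]\to0$, for all test graphs. Then the union has the same two properties, and its limit is the traffic product of the individual limits.*

The complex conjugate of $\tau[T]$ is again of the form $\tau[T']$. So the two properties imply that each $\tau[T]$ converges in $L^2$ to a constant.

## 1. Statement of the main theorem and applications

### 1.1. The traffic product as a pair of operators

Fix $m,d\ge1$ and let $S=\{\pm1,\dots,\pm d\}$. A *tree of copies* $\omega$ is a set of vertices with the following structure.

- The vertices are partitioned into *copies*, each identified with $[m]$. The position of a vertex in its copy is its *type*.
- There are bijections $u_s$ of the vertices, $s\in S$, with $u_{-s}=u_s^{-1}$. The *half-edges* $(v,s)$ and $(u_sv,-s)$ form an edge between the copies of $v$ and $u_sv$.
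- The resulting graph on the copies is a tree.

The *branch behind* $(v,s)$ is the part separated from $v$ by this edge. Its *entry vertex* is $u_sv$.

Let $\Omega$ be the space of rooted trees of copies $(\omega,o)$. We give it the law under which the type of $o$, and the types of the vertices through which the other copies are entered from $o$, are independent and uniform. This is the local limit, as $n\to\infty$, of $[m]\times[n]$ with $d$ uniform permutations and a uniform root. In particular it satisfies the mass transport principle [AL]:
$$\mathbb E\sum_vf(\omega,o,v)=\mathbb E\sum_vf(\omega,v,o).$$

A family $\mathbf B$ of $m\times m$ matrices acts on $\ell^2(\omega)$ copy by copy, and $u_s$ acts by $\delta_v\mapsto\delta_{u_sv}$. A polynomial $P$ thus gives an operator $P_\omega=P(\mathbf B,\mathbf u)$.

**Definition 1.1.** Let $P_\Phi=\bigoplus_\omega P_\omega$, and let $P_\Psi$ act on $\mathbb C^r\otimes L^2(\Omega)$ by
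$$(P_\Psi f)(\omega,v)=\sum_wP_\omega(v,w)f(\omega,w).$$
For self-adjoint $P$, set
$$\Sigma_P=\operatorname{spec}P_\Phi\cup\operatorname{spec}P_\Psi,\qquad \mu_P(h)=\mathbb E\,\mathrm{tr}\,h(P_\omega)(o,o).$$

Both maps are ${}^*$-representations, the second by mass transport. The quantities $\mathbb E P_\omega(o,o)$ and $\langle\mathbb 1,P_\Psi\mathbb 1\rangle$ are the trace and the anti-trace, in the sense of [M], of the limit of $P(\mathbf B\otimes I_n,\mathbf U)$. The operator $P_\Phi$ is close to the amalgamated free constructions of [I, T], and $P_\Psi$ is an operator of a graphing, as in [BSV]. For $m=1$ we obtain the regular and trivial representations of the free group.

Given families $\mathbf B^{(1)},\dots,\mathbf B^{(L)}$ of the same size, take $d=L$ and let $\mathbf B$ be their union. Their *product* is
$$\mathbf a=(u_\ell\mathbf B^{(\ell)}u_\ell^*)_{\ell\le L}.$$
We write $\Sigma_{P(\mathbf a)}$ and $\mu_{P(\mathbf a)}$ for the corresponding objects. They do not change when one family is conjugated by a permutation $\pi$ of $[m]$, because replacing $u_\ell$ by $u_\ell\pi$ preserves the law on $\Omega$.

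### 1.2. Main results

**Theorem 1.2 (Strong asymptotic traffic independence).** *Let $\mathbf A_N^{(1)},\dots,\mathbf A_N^{(L)}$ be independent families of $N\times N$ random matrices, with union $\mathbf A_N$. Assume the following.*

1. *All the families but possibly one are permutation invariant.*
2. *The operator norms of the matrices are tight.*
3. *For each $\ell$ and each test graph $T$, the variables $\tau_{\mathbf A_N^{(\ell)}}[T]$ are tight.*

*Let $\mathbf a_N$ be the product of the realized families, with $m=N$. Then for every self-adjoint polynomial $P$ and every $\varepsilon>0$,*
$$\mathbb P\Big(\operatorname{spec}P(\mathbf A_N)\subset\Sigma_{P(\mathbf a_N)}+(-\varepsilon,\varepsilon)\Big)\longrightarrow1.\tag{1.1}$$
*Moreover, if (1) holds and the norms are at most $K$, then*
$$\Big|\mathbb E\,\tfrac1N\mathrm{Tr}\,h(P(\mathbf A_N))-\mathbb E\,\mu_{P(\mathbf a_N)}(h)\Big|\le\frac CN\|h\|_{C^k}\tag{1.2}$$
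*for all $N$ and all $h\in C^k(\mathbb R)$, where $C$ and $k$ depend only on $P$ and $K$.*

The hypotheses of Theorem A imply (1) and (3). So (1.1) holds for every model covered by Theorem A whose norms are tight. The rate in (1.2) is optimal, since $\mathbb E\,\mathrm{Tr}(U_1+U_1^*)=2$.

We deduce (1.1) from the following statement.

**Theorem 1.3.** *Let $N=m_Nn_N\to\infty$, and let $\mathbf B_N$ be traffic bounded families of size $m_N$. For every self-adjoint polynomial $P$ and every $\varepsilon>0$, with probability tending to one,*
$$\operatorname{spec}P(\mathbf B_N\otimes I_{n_N},\mathbf U)\subset\Sigma_{P(\mathbf B_N,\mathbf u)}+(-\varepsilon,\varepsilon).$$
*If $\mathbf B_N=\mathbf B$ is fixed, this spectrum converges in probability to $\Sigma_{P(\mathbf B,\mathbf u)}$ for the Hausdorff distance.*

The general case is $n_N=1$. Since $\mathbf B\otimes I_n$ and $\mathbf B$ have the same traffic distribution, the last assertion shows that $\Sigma_P$ cannot be replaced by a smaller closed set depending only on that distribution.

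### 1.3. Applications

Recall that *strong convergence* means convergence of the normalized trace and of the norm of every polynomial. The next result is an analogue for the symmetric group of the theorem of Collins and Male [CM].

**Corollary 1.4 (Strong asymptotic freeness).** *For $\ell\le L$, let $\mathbf B_N^{(\ell)}$ be traffic bounded families of size $N$ commuting with $\mathbb J$. Assume the following.*

1. *The restriction of $\mathbf B_N^{(\ell)}$ to $\mathbb 1^\perp$ converges strongly to a family $\mathbf b_\ell$ generating a $C^*$-algebra $\mathcal A_\ell$ with faithful trace $\tau_\ell$.*
2. *For every scalar polynomial $P$, we have $\max_i|P(\mathbf B_N^{(\ell)})(i,i)-\tau_\ell(P(\mathbf b_\ell))|\to0$.*

*Then $(U_\ell\mathbf B_N^{(\ell)}U_\ell^*)_{\ell\le L}$, restricted to $\mathbb 1^\perp$, converges strongly in probability to $(\mathbf b_\ell)_{\ell\le L}$ in the reduced free product of the $(\mathcal A_\ell,\tau_\ell)$.*

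Here are two cases.

- **Matrices with a transitive symmetry.** Suppose that each family has bounded norms and commutes with a transitive group of permutations, as circulant matrices do. Then only (1) needs to be checked.
- **Free products of groups.** Suppose that finitely generated groups $\Gamma_\ell$ have actions on $[N]$ converging strongly on $\mathbb 1^\perp$ to their regular representations, and that each nontrivial element eventually has no fixed point. After independent uniform relabellings, the action of $\Gamma_1*\dots*\Gamma_L$ converges strongly on $\mathbb 1^\perp$ to its regular representation.

**Corollary 1.5 (Friedman's bound for arbitrary degrees).** *Fix $\delta\ge2$. Consider the configuration model with any degree sequence whose entries are at least $\delta$ and whose even sum $N$ tends to infinity. With probability tending to one, all eigenvalues of the random walk matrix, apart from one eigenvalue $1$, have modulus at most*
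$$\frac{2\sqrt{\delta-1}}\delta+\varepsilon.$$

No upper bound on the degrees is required. For bounded degrees with a limiting law of minimum $\delta$, Dogon and Maor [DM] identify $2\sqrt{\delta-1}/\delta$ as the edge of the limiting spectral distribution. They point out that for $\delta\ge3$ this does not establish convergence of the second eigenvalue. Corollary 1.5 gives this convergence whenever no degree is smaller than $\delta$.

**Remark 1.6.** In general (1.1) is only an inclusion. The set $\Sigma_P$ accounts for all trees of copies, including configurations too unlikely to occur at size $N$. In particular, we do not obtain the sharp edge for a general dense matrix combined with a non-scalar diagonal matrix. We also give no rate in (1.1).

## 2. A uniform first order estimate

**Proposition 2.1.** *Let $P$ be a self-adjoint polynomial and let $K>0$. There exist $C$ and $k$ such that, for all $m,n\ge1$ and all families $\mathbf B$ of size $m$ with norms at most $K$,*
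$$\big|\mathbb E\,\mathrm{Tr}\,h(P(\mathbf B\otimes I_n,\mathbf U))-mn\,\mu_P(h)\big|\le C\|h\|_{C^k}.$$

### 2.1. Presentation of the method

Let $F_n(h)$ denote the expectation above. All spectra lie in a fixed interval, and local convergence gives $F_n(h)/(mn)\to\mu_P(h)$. By summing a geometric series, it suffices to prove
$$|F_{2n}(h)-2F_n(h)|\le C\|h\|_{C^k}.$$
Replacing $\mathbf B$ by $\mathbf B\otimes I_n$, we may take $n=1$ and $m=N$. By the Helffer–Sjöstrand formula, it is enough to prove a bound $C\eta^{-C}$ for $h=(z-\cdot)^{-1}$, with $z$ in a bounded set and $\eta=\operatorname{Im}z\in(0,1]$. In this section constants depend only on $P$ and $K$.

We use the self-adjoint linearization [An, BMS]. There is a self-adjoint polynomial of degree one,
$$H=\begin{pmatrix}H_0&Y^*\\Y&Q\end{pmatrix},$$
such that $Q^{-1}$ is a polynomial and $P=H_0-Y^*Q^{-1}Y$. Let $\pi$ be the projection on the first block and set $G=(z\pi-H)^{-1}$. The Schur complement formula gives
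$$\mathrm{Tr}(z-P)^{-1}=\mathrm{Tr}\,\pi G,\qquad\|G\|\le C/\eta,$$
whatever the permutations. We write $H=X+\sum_j(c_j\otimes U_j+c_j^*\otimes U_j^*)$ with $X$ deterministic.

### 2.2. Proof

**Step 1: interpolation.** Let $\mathbf B\oplus\mathbf B$ act on $[2N]=I_+\sqcup I_-$. For $\kappa\in\{0,\dots,N\}^d$, take independent permutations $\sigma_j$, with $\sigma_j$ uniform among those sending exactly $\kappa_j$ points of $I_+$ into $I_-$. Let $f(\kappa)=\mathbb E\,\mathrm{Tr}\,\pi G$.

Then $f(0)=2F_1$. Moreover $F_2$ is the average of $f(\kappa)$ over independent hypergeometric $\kappa_j$, of mean $N/2$ and variance at most $N/4$. The event $\max_j\kappa_j>3N/4$ has probability $O(1/N)$, and $|f|\le CN/\eta$. It therefore suffices to show that increasing one coordinate $\kappa_j\le3N/4$ by one changes $f$ by at most $C\eta^{-C}/N$.

Write $\sigma=\sigma_j$. Put $s_x=\pm1$ if $x$ and $\sigma x$ both lie in $I_\pm$, and $s_x=0$ otherwise. Let $\Delta(x,y)$ be the change in $\mathrm{Tr}\,\pi G$ when $\sigma$ is replaced by $\sigma\circ(x\,y)$.

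On the event $s_xs_y=1$, this replacement is a measure preserving involution, so these pairs contribute zero in expectation. If $(x,y)$ is uniform among the $(N-\kappa_j)^2$ pairs with $s_x=1$ and $s_y=-1$, the new permutation has the law of parameter $\kappa_j+1$. Indeed, its law is invariant under left and right multiplication by $S_N\times S_N$. Hence the increment of $f$ equals
$$-\frac1{2(N-\kappa_j)^2}\,\mathbb E\sum_{x,y}s_xs_y\Delta(x,y).$$
It remains to prove
$$\Big|\mathbb E\sum_{x,y}s_xs_y\Delta(x,y)\Big|\le CN\eta^{-C}.\tag{2.1}$$

**Step 2: the effect of one transposition.** Set
$$E_x=(I\otimes\delta_x,\ I\otimes\delta_{\sigma x}),\qquad D=E_x-E_y,\qquad\beta=\begin{pmatrix}0&c_j^*\\c_j&0\end{pmatrix}.$$
The transposition replaces $H$ by $H-D\beta D^*$. Let $G'$ be the new resolvent, and let $g=D^*GD$ and $\tilde g=D^*G\pi GD$. The resolvent identity gives
$$(1+\beta g)^{-1}=1-\beta D^*G'D,\qquad\Delta(x,y)=-\mathrm{tr}\big[(1+\beta g)^{-1}\beta\tilde g\big].$$

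Thus $w=(g,\tilde g)$ lies in a real vector space of fixed dimension, and satisfies $|w|\le C\eta^{-2}$ and $|\det(1+\beta g)|\ge\eta^C/C$. Multiply the rational function above by smooth cutoffs in $|w|^2$ and $|\det(1+\beta g)|^2$ at these scales. We obtain a compactly supported function $\varphi$, independent of the permutations, with $\Delta(x,y)=\varphi(w)$. Its derivatives of any fixed order, and the diameter of its support, are at most $C\eta^{-C}$. Consequently
$$\varphi(w)=\int\hat\varphi(\theta)e^{i\langle\theta,w\rangle}\,d\theta,\qquad\int(1+|\theta|)^2|\hat\varphi(\theta)|\,d\theta\le C\eta^{-C}.\tag{2.2}$$

**Step 3: the signed sum.** Let $w_{xy}=(E_x^*GE_y,\ E_x^*G\pi GE_y)$, so that $w=w_{xx}+w_{yy}-w_{xy}-w_{yx}$. Each real coordinate of $w_{xy}$ is the $(x,y)$ entry of a matrix of norm at most $C\eta^{-2}$.

Fix $\theta$ and put $a_x=s_xe^{i\langle\theta,w_{xx}\rangle}$. Then
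$$s_xs_ye^{i\langle\theta,w\rangle}=a_xa_y\Big(1-i\langle\theta,w_{xy}+w_{yx}\rangle+O\big(|\theta|^2(|w_{xy}|^2+|w_{yx}|^2)\big)\Big).$$
After summation over $x,y$, the second term is $O(N|\theta|\eta^{-2})$ by the operator norm bound. The third is $O(N|\theta|^2\eta^{-4})$ by the Hilbert–Schmidt bound. The first is $Z^2$, where $Z=\sum_xa_x$.

Exchanging $I_+$ and $I_-$ preserves the model and reverses the signs $s_x$. So $\mathbb EZ=0$.

To bound the variance, realize each $\sigma_i$ by multiplying a fixed permutation on both sides by uniform elements of $S_N\times S_N$. Then $Z$ is a function of $4d$ independent uniform permutations of $[N]$. Multiplying one of them by a transposition changes at most two of the $s_x$ and $E_x$. It changes $G$ and $G\pi G$ by at most $C\eta^{-3}$ in trace norm. Hence it changes $Z$ by at most $C(1+|\theta|)\eta^{-3}$. The martingale that reveals the values of the permutations one at a time gives
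$$\mathbb E|Z|^2\le CN(1+|\theta|)^2\eta^{-6}.$$
Integrating these three bounds against (2.2) proves (2.1). ∎

## 3. The first correction

In this section we consider a self-adjoint *pencil*
$$H=X+\sum_{s\in S}c_s\otimes u_s,\qquad X=X^*\in\mathrm M_r\otimes\mathrm M_m,\quad c_{-s}=c_s^*.$$
Let $H^{(n)}$ be its evaluation at $(X\otimes I_n,\mathbf U)$, and let $N=mn$. We regard $X$ as a family of $r^2$ matrices of size $m$.

### 3.1. Expansion of the moments

**Lemma 3.1.** *For each $p$ there is a number $\nu_p$, independent of $n$, such that for $N\ge2p$,*
$$\mathbb E\,\mathrm{Tr}(H^{(n)})^p=N\mu_H(\lambda^p)+\nu_p+O(1/N).$$
*The implicit constant depends only on $p$, the $c_s$, and a bound on finitely many $\tau_X[T]$.*

*Proof.* The trace is a linear combination of graph sums over cycles. As in [M, Section 2.1], write each of them as a sum, over the quotient graphs, of sums over injective labellings.

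Suppose a quotient has $e_j$ distinct edges labelled $U_j$. The expectation of the permutation entries is zero if these edges are incompatible. Otherwise it is
$$\prod_j\big[N(N-1)\cdots(N-e_j+1)\big]^{-1}.$$
Deleting these edges leaves at most $1+\sum_je_j$ components. By Möbius inversion, the remaining injective sum is a fixed linear combination of terms $N^c\prod_{i\le c}\tau_X[T_i]$ with $c\le1+\sum_je_j$.

The moment is therefore a rational function of $N$ of degree at most one, whose coefficients are polynomials in the $\tau_X[T]$. Expand it at infinity. Letting $n\to\infty$ identifies the leading coefficient. ∎

### 3.2. Growth of the correction

**Proposition 3.2.** *Let $\rho=\|H_\Phi\|$ and $R=\max(\rho,\|H_\Psi\|)$. Then $\limsup_p|\nu_p|^{1/p}\le R$.*

Here $X$ is fixed, so constants may depend on $m$. We start with a norm bound.

**Lemma 3.3.** *Start from one or two trees of copies. Delete some edges, and possibly join two freed half-edges $(x,s)$ and $(y,-s)$. If no cycle is created, the resulting operator has norm at most $\rho$. The same holds if exactly the edges of $(x,s)$ and $(y,-s)$ are deleted from one tree and joining them creates a cycle.*

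*Proof.* A component without a cycle extends to a tree of copies, so its operator is a compression of some $H_\omega$.

For the component with a cycle, take replicas indexed by $\mathbb Z$, and join $x$ in each replica to $y$ in the next. This is a tree of copies. By Fourier transform, its operator is the direct integral of the operators in which the new edge has weight $e^{i\theta}c_s$. These depend continuously on $\theta$ in norm, so the one with $\theta=0$ has norm at most $\rho$. ∎

*Proof of Proposition 3.2.*

**Step 1: a formula for $\nu_p$.** Expand $(H^{(n)})^p(o,o)$ as a sum over closed walks, with $o$ uniform. A step either stays in a copy, with an entry of $X$ as weight, or goes from $v$ to $u_sv$, with weight $c_s$. Weights are multiplied from right to left. Reveal each edge when it is first crossed.

Suppose that the revealed edges form a tree, with $e_j$ edges of label $\pm j$ and $e=\sum_je_j$. Suppose the walk is about to cross an unrevealed half-edge $(x,s)$. The visited copies contain
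$$f=m(e+1)-e_{|s|}$$
unrevealed half-edges of label $-s$. Each of them is the partner of $(x,s)$ with probability $1/N+O(N^{-2})$. The partner lies in a new copy and has a given type with probability
$$\frac{n-e-1}{N-e_{|s|}}=\frac1m\Big(1-\frac fN+O(N^{-2})\Big).$$

Collecting the terms of order $1/N$ gives $\nu_p=\nu_p'-\nu_p''$. The term $\nu_p'$ comes from walks that close exactly one cycle. The term $\nu_p''$ comes from the corrections $f/N$ along walks in a tree.

**Step 2: walks in a tree.** For a closed walk $\gamma$ in $\omega$, let $W(\gamma)$ be its weight and let $e_j$ count its distinct edges of label $\pm j$. Summing $f$ over the first crossings gives
$$\nu_p''=\mathbb E\sum_\gamma\mathrm{tr}\,W(\gamma)\Big(m\frac{e(e+1)}2-\sum_j\frac{e_j(e_j-1)}2\Big).$$

The polynomial $\mathbb E\sum_\gamma\mathrm{tr}\,W(\gamma)\prod_jt_j^{e_j}$ is the $p$-th moment at the root after each edge of label $\pm j$ is independently kept with probability $t_j$. By Lemma 3.3 it is bounded by $r\rho^p$ on $[0,1]^d$. It has degree at most $p$ in each variable.

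The number $\nu_p''$ is a fixed combination of its derivatives of order at most two at $(1,\dots,1)$. Markov's inequality for polynomials therefore gives $|\nu_p''|\le Cp^4\rho^p$.

**Step 3: walks closing a cycle.** It remains to show that $\sum_p\nu_p'z^{-p-1}$ extends holomorphically to $|z|>R$.

Fix $s$ and vertices $x,y$ of $\omega$ with $y\ne u_sx$. Let $H^0$ be $H_\omega$ with the edges of $(x,s)$ and $(y,-s)$ deleted. Let $H^1$ be obtained from $H^0$ by joining these two half-edges. Denote the resolvents of $H_\omega,H^0,H^1$ at $z$ by $G,G^0,G^1$.

A walk that closes its cycle along this new edge has three parts:

- a walk of $H^0$ from $o$ to $x$ that visits the copy of $y$;
- the step from $x$ to $y$;
- an arbitrary walk of $H^1$ from $y$ to $o$.

Let $v$ be the vertex through which the copy of $y$ is entered from $o$, with $v=o$ if this copy contains $o$. The first part visits the copy exactly when it visits $v$. Decomposing at the first visit to $v$, its generating function is $G^0(x,v)G^0(v,v)^{-1}G^0(v,o)$. Hence for large $|z|$,
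$$\sum_p\nu_p'z^{-p-1}=\mathbb E\sum_{s,x,y}\mathrm{tr}\big[G^1(o,y)\,c_s\,G^0(x,v)\,G^0(v,v)^{-1}\,G^0(v,o)\big].$$
Terms in which the deletions separate $o$ from $x$ or from $y$ vanish. All sums converge absolutely for large $|z|$.

By mass transport we take $y$ as the root and sum over $o$. For $v$ in the copy of $y$, let $\chi_v$ be the projection on the vertex $v$ together with the branches behind its half-edges. These are exactly the positions of $o$ that give this $v$. The series becomes a finite sum, over $s$ and the type of $v$, of terms
$$\mathbb E\sum_{x\ne u_{-s}y}F(x),\qquad F(x)=\mathrm{tr}\big[c_s\,G^0(x,v)\,G^0(v,v)^{-1}\,(G^0\chi_vG^1)(v,y)\big].\tag{3.1}$$

**Step 4: isolating the linear term.** Let $E$ have five block columns $I_r\otimes\delta_w$. They are indexed by a first group of slots $w=x,\ u_sx$ and a second group $w=v,\ y,\ u_{-s}y$, with repetitions allowed. Then $H^i=H_\omega+EK^iE^*$ for fixed matrices $K^0,K^1$. The matrix $K^0$ is block diagonal with respect to the two groups.

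Put $g=E^*GE$ and $g'=E^*G\chi_vGE$. The resolvent identity gives
$$E^*G^0E=(1-gK^0)^{-1}g,\qquad E^*G^0\chi_vG^1E=(1-gK^0)^{-1}g'(1-K^1g)^{-1}.$$
Thus $F(x)=\varphi(g,g')$ for a fixed rational function $\varphi$ involving three inverses.

These inverses are bounded, uniformly in $\omega,x,y$ and locally uniformly on $|z|>\rho$. Indeed, Lemma 3.3 bounds
$$(1-gK^0)^{-1}=1+E^*G^0EK^0\quad\text{and}\quad(1-K^1g)^{-1}=1+K^1E^*G^1E,$$
and the Schur complement formula bounds $G^0(v,v)^{-1}$ by $|z|+\rho+\rho^2/(|z|-\rho)$.

The same bounds hold at the block diagonal parts $(\bar g,\bar g')$ of $(g,g')$. This remains true if the two diagonal blocks are taken from two unrelated rooted trees. The reason is that $\bar g$ then corresponds to placing the two groups of slots in two disjoint trees, where no cycle is created. So $\varphi$ is holomorphic and bounded on a neighbourhood of uniform size of all these points.

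Let $\kappa(x)=|g-\bar g|+|g'-\bar g'|$. The off-diagonal blocks consist of entries of bounded operators in finitely many fixed rows or columns. Therefore $\sum_x\kappa(x)^2\le C$.

At $(\bar g,\bar g')$ the factor $G^0(x,v)$ vanishes, since $K^0$ is block diagonal. Its differential there involves only the off-diagonal block $g_{12}$. The remaining factor involves only $\bar g$ and $g'_{22}$. Taylor's formula gives
$$F(x)=\mathrm{tr}\big[\Lambda\big(\xi_z(\omega,x),\zeta_z(\omega,y)\big)\,g_{12}\big]+O(\kappa(x)^2),\tag{3.2}$$
where $\xi_z=g_{11}$, $\zeta_z=(g_{22},g'_{22})$, and $\Lambda$ is rational. When $\kappa(x)$ is not small, (3.2) holds because all its terms are bounded.

The remainders in (3.2) are holomorphic in $z$ and absolutely summable, with locally uniform bounds. Their contribution to (3.1) is therefore holomorphic on $|z|>\rho$. So is the linear term with $x=u_{-s}y$, which we may add.

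**Step 5: the linear term.** Each entry of $g_{12}$ has the form $(W^*GW')(x,y)$. Here $W\in\{1,u_s\}$, and $W'$ is either $1$, or $u_{-s}$, or the $m\times m$ matrix sending every basis vector to the one of the type of $v$. We are left with finitely many expressions
$$\mathbb E\sum_x\Lambda_0\big(\xi_z(\omega,x),\zeta_z(\omega,y)\big)\,(W^*GW')(x,y)_{ab},\tag{3.3}$$
where $\Lambda_0$ is a scalar entry of $\Lambda$ and $a,b\le r$.

Let $\mathcal L_z$ be the integral operator on $L^2(\Omega)$ with kernel
$$(\omega_1,\omega_2)\mapsto\Lambda_0(\xi_z(\omega_2),\zeta_z(\omega_1)).$$
We claim that it is trace class and holomorphic in trace norm on $|z|>\rho$.

To see this, fix $z_0$. The function $\Lambda_0$ is holomorphic and bounded on polydiscs of a common radius around all points $(\xi_{z_0}(\omega_2),\zeta_{z_0}(\omega_1))$. Partition $\Omega$ into finitely many cells on which $\xi_{z_0}$ and $\zeta_{z_0}$ vary by less than a quarter of this radius. On each product of two cells, expand $\Lambda_0$ in a Taylor series. For $z$ near $z_0$, the kernel becomes $\sum_i\psi_{i,z}(\omega_1)\phi_{i,z}(\omega_2)$. The factors are holomorphic with values in $L^\infty(\Omega)$, and
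$$\sum_i\sup_z\|\psi_{i,z}\|_\infty\|\phi_{i,z}\|_\infty<\infty.$$
This proves the claim.

Let $\mathcal B_z$ be the $(a,b)$ block of $W_\Psi^*(z-H_\Psi)^{-1}W'_\Psi$. For large $|z|$, mass transport and the definition of $H_\Psi$ show that (3.3) equals
$$\sum_i\langle\overline{\phi_{i,z}},\mathcal B_z\psi_{i,z}\rangle=\mathrm{Tr}(\mathcal B_z\mathcal L_z).$$
The right-hand side is holomorphic on $|z|>R$. ∎

## 4. Proof of the main theorem

### 4.1. Two lemmas

**Lemma 4.1.** *In the setting of Theorem 1.3, let $H$ be a self-adjoint pencil in which $X$ is a polynomial in $\mathbf B_N$. Let $R_N$ be as in Proposition 3.2. Then $\|H^{(n_N)}\|\le R_N+\varepsilon$ with probability tending to one.*

*Proof.* By Proposition 2.1, the distributions
$$\nu^{N,n}(h)=\mathbb E\,\mathrm{Tr}\,h(H^{(n)})-m_Nn\,\mu_H(h)$$
are supported in a fixed interval and bounded by $C\|h\|_{C^k}$, uniformly in $N$ and $n$.

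Fix $\mathbf B_N$ and let $n\to\infty$. By Lemma 3.1 and the density of polynomials, $\nu^{N,n}$ converges to a distribution $\nu^N$ with the same bound and with moments $\nu_p$. By Proposition 3.2, its Stieltjes transform extends holomorphically to $|z|>R_N$. The inversion formula then shows that $\nu^N$ is supported in $[-R_N,R_N]$.

Traffic boundedness and Lemma 3.1 give $(\nu^{N,n_N}-\nu^N)(h)\to0$ for every polynomial $h$. By the uniform bound, this extends to every smooth $h$.

We may pass to a subsequence along which $R_N\to R$. Choose a smooth $h\ge0$ that vanishes on $[-R-\varepsilon/4,R+\varepsilon/4]$ and equals $1$ outside $[-R-\varepsilon/2,R+\varepsilon/2]$. For large $N$ we have $\mu_H(h)=\nu^N(h)=0$. Hence $\mathbb E\,\mathrm{Tr}\,h(H^{(n_N)})\to0$, and Markov's inequality concludes the proof. ∎

The next lemma is Pisier's linearization argument [P].

**Lemma 4.2.** *Let $\mathbf x_N,\mathbf y_N$ be bounded families of operators. Let $\mathcal S$ be a self-adjoint space of scalar polynomials containing $1$ and the variables. Assume that each variable $x$ either is unitary in both families or satisfies $x^*x,xx^*\in\mathcal S$. Suppose that*
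$$\limsup_N\big(\|H(\mathbf y_N)\|-\|H(\mathbf x_N)\|\big)\le0$$
*for all $r$ and all self-adjoint $H\in\mathrm M_r(\mathcal S)$. Then for every self-adjoint polynomial $P$ and every $\varepsilon>0$, for $N$ large enough,*
$$\operatorname{spec}P(\mathbf y_N)\subset\operatorname{spec}P(\mathbf x_N)+(-\varepsilon,\varepsilon).$$
*If $\mathbf y_N$ is random and the hypothesis holds in probability, so does the conclusion.*

*Proof.* Let $\mathbf x,\mathbf y$ be the images of the families in $C^*$-ultraproducts along a free ultrafilter. By the hypothesis and self-adjoint dilation, the map $H(\mathbf x)\mapsto H(\mathbf y)$ is a unital complete contraction on $\mathcal S(\mathbf x)$. By Arveson's theorem it has a unital completely positive extension to $C^*(\mathbf x)$.

Every variable lies in the multiplicative domain of this extension, which is therefore a ${}^*$-homomorphism. Thus $\operatorname{spec}P(\mathbf y)\subset\operatorname{spec}P(\mathbf x)$. As the ultrafilter is arbitrary, the conclusion follows.

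In the random case, every subsequence has a further subsequence along which the hypothesis holds almost surely for a countable dense set of $H$. ∎

### 4.2. Proof of Theorem 1.3

Let $\mathcal S$ be spanned by the polynomials in $\mathbf B$ and by the $u_s$. Apply Lemmas 4.1 and 4.2, with $\mathbf x_N$ the direct sum of the two representations of Definition 1.1. This gives the inclusion.

Now let $\mathbf B$ be fixed. The empirical frequency of each rooted ball in the finite model converges in probability to its probability in $\Omega$, by local convergence and bounded differences. Every ball of a tree of copies has positive probability.

A point of $\operatorname{spec}P_\Phi$ has finitely supported approximate eigenvectors in trees of copies. With probability tending to one, the corresponding balls occur in the finite model, and the vectors can be transplanted there.

A point $\lambda\in\operatorname{spec}P_\Psi$ has approximate eigenvectors $f$ that depend only on a ball around the root. Evaluate $f$ at every vertex of the finite model, with value zero where the ball is not a tree. The resulting vector $f_N$ satisfies, in probability,
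$$\tfrac1N\|f_N\|^2\to\|f\|^2,\qquad\tfrac1N\|(P-\lambda)f_N\|^2\to\|(P_\Psi-\lambda)f\|^2.$$

So each point of the compact set $\Sigma_P$ is approached by eigenvalues. ∎

### 4.3. Proof of Theorem 1.2

Conjugating all the families by a common uniform permutation does not change the spectrum. By hypothesis (1) and the invariance noted in Section 1.1, we may therefore replace $P(\mathbf A_N)$ by $P\big((U_\ell\mathbf A_N^{(\ell)}U_\ell^*)_\ell\big)$, keeping the same $\Sigma$ and $\mu$. Proposition 2.1, applied conditionally on $\mathbf A_N$, gives (1.2).

Suppose that (1.1) fails with probability at least $2\theta>0$ along a subsequence. By (2) and (3), there are events of probability at least $1-\theta$ on which the norms and the countably many $\tau_{\mathbf A_N^{(\ell)}}[T]$ obey bounds independent of $N$. We can thus select deterministic realizations, each family traffic bounded, for which the conditional failure probability is at least $\theta$.

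Along a further subsequence, each family converges in traffic distribution. Conjugate the families by independent uniform permutations. Theorem A, which also holds along subsequences, shows that all joint quantities $\tau[T]$ then converge in $L^2$. Hence, along another subsequence, there are deterministic conjugations for which the union is traffic bounded.

These conjugations change neither $\Sigma$ nor the failure probability. This contradicts Theorem 1.3 with $n_N=1$. ∎

## 5. Examples and applications

### 5.1. Orienting the two representations

In a tree, all edges can be oriented towards a fixed copy. The next lemma provides a substitute in $L^2(\Omega)$. We denote by $E_{ii}$ the diagonal matrix units of $\mathrm M_m$. Let $Q_0$ be the projection on the constants in $L^2(\Omega)$, and set $Q_0=0$ in $\ell^2(\omega)$.

**Lemma 5.1.** *In each $\ell^2(\omega)$, and in $L^2(\Omega)$, there are pairwise orthogonal projections $q_{i,s}\le1-Q_0$, indexed by $[m]\times S$ and commuting with $\mathrm M_m$, such that the projections $p_s=\sum_iE_{ii}q_{i,s}$ satisfy*
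$$p_s+u_s^*p_{-s}u_s\ge1-Q_0.\tag{5.1}$$

*Proof.* In $\ell^2(\omega)$, fix a base copy. Let $q_{i,s}$ project on the copies whose half-edge $(i,s)$ points towards the base. Exactly one end of each edge does so, which gives (5.1).

The space $L^2(\Omega)$ is the tensor product of $\mathbb C^m$, which records the type of the root, with the $L^2$ spaces of the branches behind the half-edges of the root copy. The algebra $\mathrm M_m$ acts on the first factor.

For a branch, let $\mathcal F_k$ be generated by the entry types of its first $k$ generations of copies, with $\mathcal F_0$ trivial. Its *depth operator* equals $k$ on $L^2(\mathcal F_k)\ominus L^2(\mathcal F_{k-1})$, and $0$ on the constants. Let $q_{i,s}$ be the joint spectral projection on which the branch behind $(i,s)$ is strictly deeper than all the other branches.

The edge of $(o,s)$ splits the rooted tree into two independent branches. The outer one is entered at $u_so$ and the inner one at $o$. Denote their depth operators by $k_{\rm out}$ and $k_{\rm in}$. A function of inner depth at most $k$, with $k\ge1$, depends only on the type of $o$ and on the first $k-1$ generations of the other branches. Therefore
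$$p_s\ge\mathbf 1\{k_{\rm out}\ge\max(k_{\rm in},1)\}.$$
Moving the root across the edge exchanges the two depths. Since $Q_0=\mathbf 1\{k_{\rm out}=k_{\rm in}=0\}$, we obtain (5.1). ∎

We use two consequences. First, for $d=L$, put $P_\ell=u_\ell p_\ell u_\ell^*$. Since $\sum_\ell p_{-\ell}\le1-Q_0$, inequality (5.1) gives
$$\sum_{\ell=1}^LP_\ell\ge(L-1)(1-Q_0).\tag{5.2}$$
Second, let $Y\in\mathrm M_r\otimes\mathrm M_m$ and $\Gamma\in\mathrm M_r$ with $\Gamma\ge0$. Decomposing along the $q_{i,\ell}$ shows that
$$Y\ge\Gamma\otimes E_{ii}\ \text{ for all }i\quad\Longrightarrow\quad u_\ell Yu_\ell^*\ge\Gamma\otimes P_\ell.\tag{5.3}$$

### 5.2. Proof of Corollary 1.5

Index $\mathbb C^N$ by the half-edges of the configuration model. Let $\Pi$ be the projection on the vectors that are constant over each vertex, and let $M$ be a fixed perfect matching. Up to zero eigenvalues, the nontrivial spectrum of the random walk has the law of the spectrum of
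$$\Pi_0M'\Pi_0,\qquad\Pi_0=U_1(\Pi-\mathbb J)U_1^*,\quad M'=U_2MU_2^*.$$
A doubly stochastic matrix satisfies $0\le\tau[T]\le1$, as one sees by keeping only a spanning tree of $T$. So Theorem 1.2 applies to the families $(\Pi,\mathbb J)$ and $M$. It remains to bound the same expression with $u_1,u_2$ in place of $U_1,U_2$.

Put $t=\sqrt{\delta-1}$. A $2\times2$ computation gives $t\mp M\ge(t-t^{-1})E_{ii}$ for every $i$. By (5.3) and (5.2),
$$\pm M'\le t-(t-t^{-1})P_2\le t^{-1}+(t-t^{-1})(P_1+Q_0).$$
We have $\Pi_0Q_0=0$. Moreover $\Pi E_{ii}\Pi\le\Pi/\delta$, so $\Pi_0P_1\Pi_0\le1/\delta$. Hence
$$\pm\Pi_0M'\Pi_0\le t^{-1}+\frac{t-t^{-1}}\delta=\frac{2t}\delta$$
in both representations. ∎

### 5.3. Proof of Corollary 1.4

By [ACDGM, Theorem 1.2], independent permutation invariant families with bounded norms are asymptotically free over the diagonal. That is, the diagonal of an alternating product of diagonally centered polynomials tends to zero in normalized Schatten norms. By hypothesis (2), this gives convergence in probability of the ${}^*$-distribution to the free product. The trace of the free product is faithful, so the lower bounds on norms follow.

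For the upper bounds, Lemma 4.2 reduces the problem to sums $h=\sum_\ell x_\ell$, where $x_\ell$ is a self-adjoint polynomial in $\mathbf b_\ell$. Replacing $h$ by $-h$, it suffices to bound the largest eigenvalue. Fix $\lambda$ and $\gamma>0$ with $\lambda-h\ge\gamma$.

**Step 1: a decomposition in the free product.** This is in the spirit of Lehner [L]. Write the free product Hilbert space as $\mathbb C\xi\oplus\bigoplus_\ell\mathcal H_\ell$, where $\mathcal H_\ell$ is spanned by the words whose last letter has index $\ell$. The operator $h$ has no entries between different spaces $\mathcal H_\ell$. So the Schur complement of $\lambda-h$ at $\xi$ is
$$\Gamma_0=\lambda-\sum_\ell s_\ell>0,\qquad s_\ell=(\mathrm{id}\otimes\tau_\ell)(x_\ell)+h_{\xi\mathcal H_\ell}(\lambda-h_{\mathcal H_\ell\mathcal H_\ell})^{-1}h_{\mathcal H_\ell\xi}.$$

The same Hilbert space is $\big(\mathbb C\xi\oplus\bigoplus_{k\ne\ell}\mathcal H_k\big)\otimes L^2(\mathcal A_\ell)$. In this form, the spaces $\mathcal H_k$ with $k\ne\ell$ are attached to each vector of $L^2(\mathcal A_\ell)$ exactly as they are to $\xi$. The Schur complement of $\lambda-h$ on $L^2(\mathcal A_\ell)$ is thus $w_\ell-x_\ell$, where $w_\ell=\lambda-\sum_{k\ne\ell}s_k$. Therefore
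$$w_\ell-x_\ell\ge\gamma,\qquad(\mathrm{id}\otimes\tau_\ell)\big[(w_\ell-x_\ell)^{-1}\big]=\Gamma_0^{-1},\qquad\sum_\ell w_\ell=\lambda+(L-1)\Gamma_0.$$

**Step 2: transfer to the matrices.** Let $X_\ell$ be the same polynomial evaluated in $\mathbf B_N^{(\ell)}$. Set $X_\ell'=X_\ell(1-\mathbb J)-t\mathbb J$, with $t$ large and fixed. This does not change the restriction to $\mathbb 1^\perp$.

By (1), we have $w_\ell-X_\ell'\ge\gamma/2$ for large $N$. By (2) and polynomial approximation of the inverse, the diagonal entries of $(w_\ell-X_\ell')^{-1}$ converge uniformly to $\Gamma_0^{-1}$. Every positive invertible $Y$ satisfies $Y\ge(Y^{-1}(i,i))^{-1}\otimes E_{ii}$. Hence, for small $\varepsilon>0$ and large $N$,
$$w_\ell-X_\ell'\ge(\Gamma_0-\varepsilon)\otimes E_{ii}\quad\text{for all }i.$$

By (5.3) and (5.2), on the range of $1-Q_0$,
$$\sum_\ell u_\ell X_\ell'u_\ell^*\le\sum_\ell w_\ell-(L-1)(\Gamma_0-\varepsilon)=\lambda+(L-1)\varepsilon.$$
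The constants form a reducing subspace, on which this operator equals $-Lt$. Theorem 1.2, applied to the families $(\mathbf B_N^{(\ell)},\mathbb J)$, gives the required bound. ∎

It remains to verify the two cases listed after Corollary 1.4. For permutation matrices we have $0\le\tau[T]\le1$, and the absence of fixed points gives (2).

For a family commuting with a transitive group, $\mathbb 1$ is an eigenvector and all polynomials have constant diagonal. More generally, a graph sum with one vertex fixed does not depend on the value of that vertex. Cutting a bridge of $T$ therefore factors $\tau[T]$ into two graph sums and a row sum, which is bounded by the operator norm. For graphs without bridges, $|\tau[T]|\le\prod_e\|A_e\|$ by Mingo and Speicher [MS]. The family is thus traffic bounded.

### 5.4. On the form of the theorem

One might hope that the joint spectrum is determined by the limiting traffic distributions together with the limiting norms in each family. This is false.

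**Example 5.2 (Limiting data do not suffice).** Let $A=\mathbb J_k\otimes I_{N/k}$, where $k=k_N\to\infty$ divides $N$. Let $D$ be a uniformly permuted diagonal matrix with as many entries $1$ as $-1$.

Every graph polynomial in $A$, in the sense of [M], has the form $\alpha(1/k)A+\beta(1/k)I$ with $\alpha,\beta$ polynomials. So the limiting traffic distribution, and the limiting norms of all graph polynomials, do not depend on the choice of $k_N$.

If $k=N$, then $ADA=0$. If $k$ grows slowly enough, then with probability tending to one some block carries only entries $1$ of $D$, and $\|ADA\|=1$.

**Example 5.3 (Traffic boundedness cannot be dropped from Theorem 1.3).** Let $N$ be even, let $W=N^{-1/2}\mathbb 1\delta_1^*$, and let $D$ be a fixed diagonal matrix of balanced signs. Consider
$$P=(\mathbb JU\mathbb J)(WU^*DUW^*)(\mathbb JU^*\mathbb J).$$
The matrix $P$ equals $\pm\mathbb J$, so it has norm $1$.

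In the two representations we have $\|\mathbb Jp_s\|\le N^{-1/2}$. By (5.1), on the range of $1-Q_0$ we can write $u=up_1+p_{-1}u(1-p_1)$. Hence $\|\mathbb Ju\mathbb J-Q_0\|\le2N^{-1/2}$. The middle factor of $P$ is a contraction whose anti-trace is the mean of the signs, which is zero. Thus $\Sigma_P$ shrinks to $\{0\}$.

**Example 5.4 (Graph polynomials).** Unlike Theorem A, the spectral inclusion does not extend to graph polynomials. The diagonal part of $U_1$ has norm $1$ with probability tending to $1-e^{-1}$, whereas the diagonal part of $u_1$ vanishes on every tree of copies.
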